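\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,float}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dt}{\mathrm{det}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{On counting modular forms in the cohomology of $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For $n\ge5$ we determine $H^{n-1}(\SL(n,\Z),E)$, the first cohomology group that can be non-zero, for every non-trivial irreducible algebraic representation $E$. It is either zero or a space of elliptic modular forms. For $E=\Sym^m$ with $m\ge n-2$ we reduce the cohomology in all degrees to that of smaller groups, and for $n\le7$ we compute it for every $m\ge1$. The case $n=4$ proves a conjecture of Bajpai and Deng.
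\end{abstract}

\tableofcontents

\section{Introduction}
The Eichler--Shimura isomorphism describes the cohomology of $\SL(2,\Z)$ with coefficients in a symmetric power in terms of elliptic modular forms. For $\GL(n,\Z)$ the same coefficient systems appear in Goncharov's work on multiple zeta values \cite{Gon}. Franke \cite{Fr} has shown that all such cohomology is computed by automorphic forms. His description leads to a spectral sequence, whose differentials are not known in general. We are interested in the following numbers.

\begin{definition}\label{def}
Let $n\ge3$, $m\ge1$ and $\varepsilon\in\Z/2\Z$, and let $\Sym^m$ be the $m$-th symmetric power of the standard representation $\C^n$. We put
\begin{equation*}
h^q(n,m,\varepsilon)=\dim H^q(\GL(n,\Z),\Sym^m\otimes\dt^\varepsilon),\qquad
h^q(n,m)=\dim H^q(\SL(n,\Z),\Sym^m).
\end{equation*}
\end{definition}

By Shapiro's lemma, $h^q(n,m)=h^q(n,m,0)+h^q(n,m,1)$. For $n=3$ these numbers are known from \cite{Gon} and from the work of Bajpai, Harder, Horozov and Moya Giusti \cite{BHHM}. Horozov gave a formula for the Euler characteristics \cite{Ho1} and determined $h^q(4,m,1)$ \cite{Ho2}; see \cite{Ho3} for further computations with the boundary spectral sequence. Bajpai and Deng computed Euler characteristics for $n=4$ and conjectured the values in the individual degrees \cite[Conjecture~22]{BD}. The assertions they leave open are that the untwisted summand has no cohomology in degrees $4$ and $6$, and that its odd cohomology lies in degree $5$ rather than $3$.

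In this paper we prove their conjecture as one case of a formula for all $n$. In Sect.~\ref{sec2} we sort the cohomology by cuspidal support and show that a support consisting of two separated parts contributes a tensor product. In Sect.~\ref{sec4} we use this to express $h^q(n,m,\varepsilon)$ through elliptic cusp forms and the cohomology of $\GL(n-1,\Z)$ and $\GL(n-2,\Z)$ with coefficients independent of $m$; see Theorem~\ref{reduction}. This holds for $m\ge n-2$, and for all $m\ge1$ if $n\le7$. Table~\ref{maintable} gives the complete answer for $n\le7$, and Corollary~\ref{BDcor} is the conjecture.

In degrees $q\le n-1$ we can treat all coefficients. Let $E$ be a non-trivial irreducible representation of $\SL(n)$. Sharpening a theorem of Borel \cite{Bo}, Li and Sun \cite{LSun} showed that $H^q(\SL(n,\Z),E)=0$ for $q<n-1$; see also \cite{BS}. A link between degree $n-1$ and elliptic modular forms is provided by the Eisenstein theta lift of Bergeron, Charollois and Garc\'ia \cite{BCG}. In Sect.~\ref{sec3} we show that, for $n\ge5$, modular forms account for the whole of this degree:
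\begin{equation}\label{intro}
H^{n-1}(\SL(n,\Z),E)\cong
\begin{cases}
M_{a+b+n}&\text{if $E$ has highest weight $(a,0,\dots,0,-b)$ with $ab=0$},\\
S_{a+b+n}&\text{if $E$ has highest weight $(a,0,\dots,0,-b)$ with $ab\ne0$},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
Our main tool is Franke's filtration, which he applied in \cite{Fr2} to the summand containing the constant functions. For $n\ge8$ and $m<n-2$ we do not determine the degrees $q\ge n$.

\section*{Notation}
We write $M_k$ and $S_k$ for the spaces of modular forms and cusp forms of weight $k$ for $\SL(2,\Z)$, and $s_k=\dim S_k$. They vanish for odd $k$. We let $\Gamma_n=\GL(n,\Z)$, with $\Gamma_0$ the trivial group.

\textbf{Coefficient systems.} For a set of integers $A=\{a_1>\dots>a_n\}$, let $E_A$ be the irreducible representation of $\GL(n)$ with highest weight $(a_1-n+1,\,a_2-n+2,\dots,a_n)$. Thus $E_{A+1}=E_A\otimes\dt$, and $E_A$ is one-dimensional exactly if $A$ is an \emph{interval}, that is, a set of consecutive integers. For an ordered partition $A=A_1\sqcup\dots\sqcup A_r$ we put
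\begin{equation*}
n_i=\#A_i,\qquad d_i=n_{i+1}+\dots+n_r,\qquad
\ell(A_1,\dots,A_r)=\sum_{i<j}\#\{(a,b)\in A_i\times A_j: a<b\}.
\end{equation*}

\textbf{Automorphic forms.} All automorphic forms are of level one, meaning right invariant under $\GL(n,\hat\Z)$. We do not fix a central character. A \emph{cuspidal} (resp.\ \emph{discrete}) representation $\pi$ is the twist by $|\dt|^{e(\pi)}$, with $e(\pi)\in\R$, of an everywhere unramified cuspidal (resp.\ discrete) automorphic representation of some $\GL(N,\A_\Q)$ with trivial central character. We identify $\pi$ with its space of level one vectors. For a standard Levi subgroup $M=\prod\GL(n_i)$, we let $I_M$ be normalized induction from the block upper triangular parabolic subgroup. Finally, $\mathcal P_M$ is the space of polynomials in the functions $\log|\dt\, g_i|$.

\section{Cuspidal supports and Franke's filtration}\label{sec2}
In this section we recall the results on automorphic forms that we need and prove the splitting result, Proposition~\ref{split}. We fix a set $A$ of $n$ integers.

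\subsection{Weight sets and groupings}
Let $\pi$ be a discrete representation of $\GL(N)$ with infinitesimal character $(x_1,\dots,x_N)$. Its \emph{weight set} $A(\pi)$ is the multiset of the numbers $\frac{n-1}2-x_i$. The mean of $A(\pi)$ is $\mu(\pi)=\frac{n-1}2-e(\pi)$. A \emph{support} for $A$ is a set $\Phi$ of cuspidal representations whose weight sets partition $A$.

By M\oe glin and Waldspurger \cite{MW}, the discrete representations are the $\sigma[k]$, where $\sigma$ is cuspidal on some $\GL(d)$ and $k\ge1$. The cuspidal support of $\sigma[k]$ is the \emph{segment}
\begin{equation*}
\sigma|\dt|^{(k-1)/2},\quad\sigma|\dt|^{(k-3)/2},\quad\dots,\quad\sigma|\dt|^{(1-k)/2}.
\end{equation*}
A \emph{grouping} of $\Phi$ is a partition of $\Phi$ into segments. We record it as the tuple $\boldsymbol\pi=(\pi_1,\dots,\pi_r)$ of the corresponding discrete representations, ordered so that $\mu(\pi_1)\le\dots\le\mu(\pi_r)$; ties are broken in any fixed way. If $\pi_i$ is a representation of $\GL(n_i)$, let $\nu(\boldsymbol\pi)\in\R^n$ list the numbers $e(\pi_i)$, each repeated $n_i$ times. With $M=\prod\GL(n_i)$, put
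\begin{equation*}
I(\boldsymbol\pi)=I_M(\pi_1\otimes\dots\otimes\pi_r\otimes\mathcal P_M).
\end{equation*}

\begin{lemma}\label{blocks}
Let $\pi=\sigma[k]$ occur in a grouping, with $\sigma$ cuspidal on $\GL(d)$ and $N=dk$. For an irreducible algebraic representation $E$ of $\GL(N)$, let $H^q(\pi,E)=H^q(\mathfrak{sl}_N,\mathrm O(N);\pi_\infty\otimes E)$.
\begin{enumerate}
\item The set $A(\pi)$ is symmetric about its mean. If $d=1$, then $\pi$ is a power of $|\dt|$ and $A(\pi)$ is an interval.
\item If $d\ge2$, then $\max A(\sigma)-\min A(\sigma)\ge11$.
\item The cuspidal $\sigma$ with weight set $\{a>b\}$ correspond to the normalized eigenforms in $S_{a-b+1}$. For every integer $c$, the space $H^*(\sigma,E_{\{a,b\}+c})$ is one-dimensional and lies in degree $1$.
\item If $d\ge2$, then $H^q(\pi,E)=0$ for $q<N-1$. If moreover $N\ge5$, this also holds for $q=N-1$.
\end{enumerate}
\end{lemma}
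\begin{proof}
Statement 1 follows from Clozel's purity lemma \cite[Lemme~4.9]{Cl} and the fact that $\Q$ has no non-trivial unramified character of finite order. Statement 2, which goes back to Mestre and Serre, is contained in \cite[Theorem~F]{CL}. Statement 3 is the Eichler--Shimura isomorphism for $\Gamma_2$.

We prove 4. By purity, $\sigma_\infty$ is, up to twist, induced from $\lfloor d/2\rfloor$ discrete series representations of $\GL(2,\R)$ and at most one unitary character. Hence $\pi_\infty$ is induced from $\lfloor d/2\rfloor$ Speh representations of $\GL(2k,\R)$ and at most one character of $\GL(k,\R)$. By \cite{Sp,VZ}, its cohomology vanishes below the degree
\begin{equation*}
R=\tfrac12\big(\tfrac12N(N+1)-D\big),
\end{equation*}
where $D$ is the dimension of the symmetric space of $\GL(k,\C)^{\lfloor d/2\rfloor}\times\GL(k,\R)^{d-2\lfloor d/2\rfloor}$. If $d=2$, then $D=k^2$ and $R=k(k+1)/2$. This equals $N-1$ for $k\le2$ and exceeds $N-1$ for $k\ge3$. If $d\ge3$, then $D\le N(k+1)/2$, so $R\ge N(N-k)/4\ge N^2/6$. This exceeds $N-2$ for all $N$, and it exceeds $N-1$ for $N\ge5$.
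\end{proof}

\subsection{The filtration}
Let $\cA_\Phi$ be the space of automorphic forms on $\GL(n)$ with cuspidal support $\Phi$. The constant terms of $f\in\cA_\Phi$ have one cuspidal component for each ordering $(\sigma_1,\sigma_2,\dots)$ of $\Phi$. If this component is non-zero, we call the vector $\lambda\in\R^n$ listing the $e(\sigma_i)$, with multiplicities, an \emph{exponent} of $f$. Let $\lambda_+$ be the point of the cone $\{x_1\ge\dots\ge x_n\}$ of dominant vectors that is nearest to $\lambda$. Its coordinates are averages of coordinates of $\lambda$. Let $\cA_\Phi^{\le t}$ consist of the forms all of whose exponents satisfy $\|\lambda_+\|\le t$, and define $\cA_\Phi^{<t}$ in the same way. This filtration has finitely many jumps.

For dominant $\nu$, let $M_\nu$ be the standard Levi subgroup centralizing $\nu$. Consider the automorphic forms on $M_\nu$ with cuspidal support $\Phi$, distributed in any way among the factors. Let $\cT_{\Phi,\nu}$ be the subspace of those for which $\nu-\lambda$ is a non-negative combination of positive roots of $M_\nu$ for every exponent $\lambda$.

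\begin{theorem}[Franke]\label{franke}
Put $H^q_\Phi(\Gamma_n,E_A)=H^q(\mathfrak{gl}_n,\mathrm O(n);\cA_\Phi\otimes E_A)$.
\begin{enumerate}
\item We have $H^q(\Gamma_n,E_A)=\bigoplus_\Phi H^q_\Phi(\Gamma_n,E_A)$, where $\Phi$ runs over the supports for $A$.
\item Taking constant terms and projecting to the central exponent $\nu$ gives an isomorphism
\begin{equation*}
\cA_\Phi^{\le t}/\cA_\Phi^{<t}\ \cong\bigoplus_{\nu\text{ dominant},\ \|\nu\|=t}I_{M_\nu}(\cT_{\Phi,\nu}).
\end{equation*}
\item The space $\cT_{\Phi,\nu}$ is spanned by the Eisenstein series on $M_\nu$ attached to the groupings with $\nu(\boldsymbol\pi)=\nu$, together with their derivatives, and
$I_{M_\nu}(\cT_{\Phi,\nu})\cong\bigoplus_{\nu(\boldsymbol\pi)=\nu}I(\boldsymbol\pi)$.
\end{enumerate}
The same statements hold for products of general linear groups.
\end{theorem}

Part 1 is \cite[Theorem~18]{Fr}, combined with the decomposition by cuspidal support \cite{FS} and Wigner's lemma. Parts 2 and 3 are \cite[Theorem~14]{Fr} and its proof; see also \cite{Wa}. Franke allows any ordering of the $\nu$ that refines the dominance order, and the Euclidean norm gives one. In general one has to take invariants in 3 under the permutations fixing $\boldsymbol\pi$. Here these are trivial, because the $\pi_i$ have disjoint weight sets.

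The cohomology of an induced module is computed by Shapiro's lemma and Kostant's theorem \cite[III.2--3]{BW}. In our notation, Kostant's theorem says that the cohomology of the nilradical with values in $E_A$ is the sum, over the ordered partitions of $A$ with parts of sizes $n_1,\dots,n_r$, of
\begin{equation}\label{kostant}
E_{A_1-d_1}\boxtimes\dots\boxtimes E_{A_r-d_r},\qquad\text{placed in degree }\ell(A_1,\dots,A_r).
\end{equation}
If the inducing module has a generalized infinitesimal character, at most one partition contributes. For a grouping this is the partition $A_i=A(\pi_i)$. Since $\mathcal P_M$ has cohomology only in degree $0$ for the Lie algebra of the center of $M$, we get
\begin{equation}\label{induced}
H^q(\mathfrak{gl}_n,\mathrm O(n);I(\boldsymbol\pi)\otimes E_A)\cong
\bigoplus_{q_1+\dots+q_r=q-\ell(A_1,\dots,A_r)}\ \bigotimes_{i=1}^rH^{q_i}(\pi_i,E_{A_i-d_i}).
\end{equation}

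\subsection{Separated supports}
Suppose that $\Phi=\Phi_1\sqcup\Phi_2$ with both parts non-empty, and let $A=A_1\sqcup A_2$ be the corresponding partition. After the twist by the square root of the modulus character, $\Phi_1$ becomes a support for $A_1-n_2$ on $\GL(n_1)$, and $\Phi_2$ becomes a support for $A_2$ on $\GL(n_2)$. We use the same letters for these twists.

\begin{proposition}\label{split}
Assume that $\mu(\sigma_1)<\mu(\sigma_2)$ and $A(\sigma_1)\ne A(\sigma_2)-1$ for all $\sigma_1\in\Phi_1$ and $\sigma_2\in\Phi_2$. Then
\begin{equation*}
H^q_\Phi(\Gamma_n,E_A)\cong\bigoplus_{q_1+q_2=q-\ell(A_1,A_2)}
H^{q_1}_{\Phi_1}(\Gamma_{n_1},E_{A_1-n_2})\otimes H^{q_2}_{\Phi_2}(\Gamma_{n_2},E_{A_2}).
\end{equation*}
\end{proposition}
\begin{proof}
Let $M=\GL(n_1)\times\GL(n_2)$. The constant term, followed by the projection to the cuspidal support $(\Phi_1,\Phi_2)$, is a map of $(\mathfrak{gl}_n,\mathrm O(n))$-modules
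\begin{equation*}
c:\cA_\Phi\longrightarrow I_M(\cA_{\Phi_1}\otimes\cA_{\Phi_2}).
\end{equation*}
We claim that $c$ is an isomorphism. Filter the target by inducing the filtration of Theorem~\ref{franke} for $M$.

An exponent $\lambda=(\lambda^1,\lambda^2)$ of $c(f)$ is also an exponent of $f$. By the first hypothesis, every coordinate of $\lambda^1$ is greater than every coordinate of $\lambda^2$. The same is then true of $\lambda^1_+$ and $\lambda^2_+$. So the nearest $M$-dominant vector $(\lambda^1_+,\lambda^2_+)$ is dominant for $\GL(n)$, and therefore equals $\lambda_+$. This shows that $c$ preserves the filtrations.

By the two hypotheses, no segment meets both $\Phi_1$ and $\Phi_2$. Hence the groupings of $\Phi$ are exactly the groupings of $\Phi_1$ followed by groupings of $\Phi_2$. By part 3 of Theorem~\ref{franke}, the same vectors $\nu$ occur for $\GL(n)$ and for $M$, and they satisfy $M_\nu\subset M$. Moreover, the forms in $\cT_{\Phi,\nu}$ have support $\Phi_1$ on the first $n_1$ coordinates and $\Phi_2$ on the others, so that $\cT_{\Phi,\nu}$ is the same space for both groups. By part 2 and the transitivity of constant terms, the map induced by $c$ on each graded piece is the sum of the isomorphisms given by induction in stages. This proves the claim.

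The proposition now follows from Shapiro's lemma, \eqref{kostant} and the K\"unneth formula.
\end{proof}

\section{The cohomology in degree $n-1$}\label{sec3}
In this section we list the groupings that have cohomology in a degree $q\le n-1$ and deduce \eqref{intro}. The following lemma is an elementary form of an inequality of Li and Schwermer \cite{LSch}.

\begin{lemma}\label{half}
Let $B$ and $B'$ be disjoint finite sets of integers, symmetric about their means $\mu\le\mu'$. Then $\ell(B,B')\ge\frac12\,\#B\,\#B'$. If both are intervals, then $\ell(B,B')=\#B\,\#B'$.
\end{lemma}
\begin{proof}
The involution $(b,b')\mapsto(2\mu-b,2\mu'-b')$ of $B\times B'$ sends the pairs with $b>b'$ to pairs with $b<b'$. The second assertion is clear.
\end{proof}

\begin{theorem}\label{first}
Let $n\ge5$, and let $E$ be a non-trivial irreducible algebraic representation of $\SL(n)$. Then $H^q(\SL(n,\Z),E)=0$ for $q<n-1$, and $H^{n-1}(\SL(n,\Z),E)$ is given by \eqref{intro}. In particular,
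\begin{equation*}
H^{n-1}(\SL(n,\Z),\Sym^m)\cong M_{m+n}\qquad\text{for all }m\ge1.
\end{equation*}
\end{theorem}
\begin{proof}
Write $E$ as the restriction of $E_A$, where $A$ is not an interval. We have to add the cohomology of $\Gamma_n$ with coefficients in $E_{A+\varepsilon}$ for $\varepsilon=0,1$. Let $\boldsymbol\pi$ be a grouping for which \eqref{induced} is non-zero in some degree $q\le n-1$.

\emph{Case 1: all $\pi_i$ are characters.} Then $r\ge2$, and Lemma~\ref{half} gives
\begin{equation*}
q\ge\sum_{i<j}n_in_j\ge n_1(n-n_1)\ge n-1.
\end{equation*}
Hence $q=n-1$, $r=2$ and $\{n_1,n_2\}=\{1,n-1\}$. So $A$ consists of an interval and an isolated point, $E$ is $\Sym^m$ or its dual for some $m\ge1$, and $\boldsymbol\pi$ is unique. The automorphism $g\mapsto{}^tg^{-1}$ exchanges the two possibilities, so let $A=\{0,\dots,n-2\}\cup\{m+n-1\}$. The coefficients on the right of \eqref{induced} are $\dt^{\varepsilon-1}$ for $\GL(n-1)$ and $\dt^{m+n-1+\varepsilon}$ for $\GL(1)$. Both must be trivial on the orthogonal group. Summing over $\varepsilon$, we get one dimension if $m+n$ is even and none otherwise.

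\emph{Case 2: some $\pi_i$ is not a character.} Put $N=n_i\ge2$. By part 4 of Lemma~\ref{blocks} we have $N<n$. Together with Lemma~\ref{half}, it also gives
\begin{equation*}
q\ge N-1+\tfrac12N(n-N)\ge n-1.
\end{equation*}
So equality holds throughout. This forces $N=2$, so that $\pi_i$ is cuspidal. It forces $r=2$, since two further members would add a positive amount to $\ell$. It also forces $\ell(A_1,A_2)=n-2$, and the other member must have cohomology in degree $0$. That member is therefore a character, and its weight set $B$ is an interval.

If $B$ were below or above both elements of $A(\pi_i)$, then $\ell(A_1,A_2)$ would be $2(n-2)$. Hence $B$ lies between them, and after a translation
\begin{equation*}
B=\{1,\dots,n-2\},\qquad A(\pi_i)=\{n-1+a,\,-b\},\qquad a,b\ge0.
\end{equation*}
Thus $E$ has highest weight $(a,0,\dots,0,-b)$, and $\pi_i$ comes from an eigenform in $S_{a+b+n}$. Conversely, for each such eigenform, \eqref{induced} is one-dimensional in degree $n-1$ for one value of $\varepsilon$ and zero for the other.

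It remains to see that these classes survive. In both cases $\boldsymbol\pi$ is the partition of its support $\Phi$ into maximal segments. Every other grouping of $\Phi$ is a proper refinement, and so has strictly larger $\|\nu\|$ by convexity. By Theorem~\ref{franke}, $I(\boldsymbol\pi)$ is a submodule of $\cA_\Phi$. The quotient is filtered by modules with no cohomology in degrees $\le n-1$. The long exact sequence now shows that $I(\boldsymbol\pi)$ and $\cA_\Phi$ have the same cohomology in these degrees. All other supports contribute nothing in these degrees. Since $\dim M_k=s_k+1$ for even $k\ge4$, the theorem follows.
\end{proof}

\begin{remark}
The proof also gives the Hecke eigenvalues. Up to a shift in $s$ and passing to the dual, the class attached to an eigenform $f$ has standard $L$-function $L(s,f)\,\zeta(s-1)\cdots\zeta(s-n+2)$. Case 1 is the case where $f$ is the Eisenstein series.
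\end{remark}

\section{Symmetric powers in all degrees}\label{sec4}
In Sect.~\ref{sec41} we prove the reduction formula for all $n$. In Sect.~\ref{sec42} we rewrite it for $n\le12$ in terms of constant coefficients, and in Sect.~\ref{sec43} we evaluate it for $n\le7$. For $\eta\in\Z/2\Z$, let $\delta_\eta=1$ if $m+n\equiv\eta\pmod2$ and $\delta_\eta=0$ otherwise. We write $\Lambda^j$ for the $j$-th exterior power of the standard representation.

\subsection{Reduction to smaller groups}\label{sec41}
\begin{theorem}\label{reduction}
Let $n\ge3$ and $m\ge1$, and assume that $m\ge n-2$ or $n\le7$. Then, for all $q\in\Z$ and $\eta\in\Z/2\Z$,
\begin{align*}
H^{q+n-1}(\Gamma_n,\Sym^m\otimes\dt^{\eta+1})\cong{}&H^q(\Gamma_{n-1},\dt^\eta)^{\oplus\delta_\eta}\\
&\oplus\ \bigoplus_{j=0}^{n-2}H^{q-j}(\Gamma_{n-2},\Lambda^j\otimes\dt^\eta)\otimes S_{m+n-j}.
\end{align*}
\end{theorem}
\begin{proof}
Put $w=m+n-1$ and $A=\{0,\dots,n-2\}\cup\{w\}$, so that $E_A=\Sym^m$. Tensoring with $\dt^{\eta+1}$ translates all weight sets by the same amount, so we may describe the supports in terms of $A$.

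Let $\Phi$ be a support, and let $\sigma\in\Phi$ be the member with $w\in A(\sigma)$. We claim that $\mu(\sigma)>n-2$. This is clear if $\sigma$ is a character. In general $\mu(\sigma)=\frac12(w+\min A(\sigma))\ge w/2$ by symmetry. If $m\ge n-2$, then $w/2>n-2$. If $n\le7$ and $\sigma$ is not a character, then $w/2\ge11/2>n-2$ by part 2 of Lemma~\ref{blocks}. This proves the claim.

It follows that $w$ is the only element of $A(\sigma)$ that is at least the mean. By symmetry, $A(\sigma)$ is $\{w\}$ or $\{w,j\}$ with $0\le j\le n-2$. All other members of $\Phi$ have mean at most $n-2$, and $w-1\notin A$ because $m\ge1$. Hence Proposition~\ref{split} applies with $\Phi_2=\{\sigma\}$. For fixed $\sigma$, the set $\Phi_1$ runs over all supports for $A_1=A\setminus A(\sigma)$. So the first factors add up to the full cohomology of $\Gamma_{n_1}$.

Suppose that $A_2=\{w\}$. Then $\ell(A_1,A_2)=n-1$. After the twist, the coefficients are $\dt^\eta$ for $\Gamma_{n-1}$ and $\dt^{m+n+\eta}$ for $\Gamma_1=\{\pm1\}$. This gives the first summand.

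Suppose that $A_2=\{w,j\}$. Then $\ell(A_1,A_2)=n-2+j$. By part 3 of Lemma~\ref{blocks}, the second factors add up to $S_{m+n-j}$, placed in degree $1$. Since $\dt^2$ is trivial on $\Gamma_{n-2}$, the coefficients of the first factor are
\begin{equation*}
E_{A_1}\otimes\dt^{\eta+1}=\Lambda^{n-2-j}\otimes\dt^{\eta+1}\cong(\Lambda^j)^\vee\otimes\dt^\eta.
\end{equation*}
The automorphism $g\mapsto{}^tg^{-1}$ removes the dual, and we obtain the $j$-th summand.
\end{proof}

\subsection{A formula for $n\le12$}\label{sec42}
For $a\ge0$ we define the Poincar\'e polynomials
\begin{equation*}
P_a^\eta(t)=\sum_q\dim H^q(\Gamma_a,\dt^\eta)\,t^q.
\end{equation*}
In particular $P_0^0=P_0^1=1$.

\begin{lemma}\label{exterior}
Let $i,j\ge0$ with $1\le i+j\le10$. Then
\begin{equation*}
\sum_q\dim H^q(\Gamma_{i+j},\Lambda^j\otimes\dt^\eta)\,t^q=t^{ij}\,P_i^{\eta+j}(t)\,P_j^{\eta+i+1}(t).
\end{equation*}
\end{lemma}
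\begin{proof}
This is immediate if $ij=0$. Otherwise $\Lambda^j=E_{A_1\sqcup A_2}$ with $A_1=\{0,\dots,i-1\}$ and $A_2=\{i+1,\dots,i+j\}$. By part 2 of Lemma~\ref{blocks}, each of $A_1$, $A_2$ and their union has only one support, and it consists of characters. The gap at $i$ ensures the hypotheses of Proposition~\ref{split}. We have $\ell(A_1,A_2)=ij$, $E_{A_1-j}=\dt^{-j}$ and $E_{A_2}=\dt^{i+1}$, which gives the formula.
\end{proof}

\begin{theorem}\label{series}
Let $3\le n\le12$ and $m\ge1$, and assume that $m\ge n-2$ or $n\le7$. Then
\begin{equation*}
\sum_qh^q(n,m,\eta+1)\,t^q=t^{n-1}\Big(\delta_\eta P_{n-1}^\eta(t)+\sum_{i+j=n-2}s_{m+n-j}\,t^{(i+1)j}\,P_i^{\eta+j}(t)\,P_j^{\eta+i+1}(t)\Big).
\end{equation*}
\end{theorem}
\begin{proof}
Substitute Lemma~\ref{exterior} into Theorem~\ref{reduction}.
\end{proof}

\subsection{The cases $n\le7$}\label{sec43}
The polynomials $P_a^\eta$ for $a\le6$ are known from the work of Soul\'e \cite{So}, Lee and Szczarba \cite{LSz}, and Elbaz-Vincent, Gangl and Soul\'e \cite{EGS}:
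\begin{equation}\label{known}
\begin{array}{ccccccc}
\toprule
a&1&2&3&4&5&6\\
\midrule
P_a^0&1&1&1&1&1+t^5&1+t^5+t^8\\
P_a^1&0&0&0&t^3&0&t^5+t^9+t^{10}\\
\bottomrule
\end{array}
\end{equation}
The last column is read off from the Voronoi complexes in \cite{EGS} as follows. The complex for $\GL(6,\Z)$ has rational homology in degrees $10,11,15$, and the complex for $\SL(6,\Z)$ has additional classes in degrees $12,15,20$. Poincar\'e duality replaces the degree $k$ by $20-k$ and twists by the orientation character $\dt$.

\begin{corollary}\label{BDcor}
Let $m\ge2$ be even. Then
\begin{equation*}
H^q(\GL(4,\Z),\Sym^m)\cong\begin{cases}S_{m+2}&q=5,\\0&q\ne5,\end{cases}\qquad
H^q(\GL(4,\Z),\Sym^m\otimes\dt)\cong\begin{cases}M_{m+4}&q=3,\\0&q\ne3.\end{cases}
\end{equation*}
For odd $m$ all these groups vanish. In terms of generating series, the first formula reads
\begin{equation*}
\sum_{m\ge1}\sum_qh^q(4,m,0)\,t^qx^m=\frac{t^5x^{10}}{(1-x^4)(1-x^6)}.
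\end{equation*}
\end{corollary}
\begin{proof}
Take $n=4$ in Theorem~\ref{series} and use \eqref{known}. The term $j=1$ vanishes, because $P_1^0P_1^1=0$. For $\eta=1$ only the term $j=2$ remains, and it gives $s_{m+2}t^5$. For $\eta=0$ we get $(\delta_0+s_{m+4})t^3$.
\end{proof}

The first formula proves the conjecture of Bajpai and Deng. The second recovers the theorem of Horozov \cite{Ho2}.

\begin{corollary}\label{small}
Let $3\le n\le7$ and $m\ge1$. Then the numbers $h^q(n,m)$ are given by Table~\ref{maintable}.
\end{corollary}
\begin{proof}
Insert \eqref{known} into Theorem~\ref{series} and add the results for $\eta=0$ and $\eta=1$.
\end{proof}

\begin{table}[H]
\caption{The cohomology of $\SL(n,\Z)$ with coefficients in $\Sym^m$, $m\ge1$. It vanishes if $n$ is even and $m$ is odd. The rows for $n=3$ agree with \cite{BHHM}.}
\label{maintable}
\renewcommand{\arraystretch}{1.3}
\begin{equation*}
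\begin{array}{ccl}
\toprule
n&m&\sum_qh^q(n,m)\,t^q\\
\midrule
3&\text{even}&s_{m+2}\,t^3\\
3&\text{odd}&(1+s_{m+3})\,t^2\\
4&\text{even}&(1+s_{m+4})\,t^3+s_{m+2}\,t^5\\
5&\text{even}&(1+s_{m+2}+s_{m+4})\,t^7\\
5&\text{odd}&(1+s_{m+5})\,t^4+s_{m+3}\,t^8\\
6&\text{even}&(1+s_{m+6})\,t^5+s_{m+6}\,t^8+s_{m+2}\,t^9+t^{10}+s_{m+2}\,t^{12}\\
7&\text{even}&(1+s_{m+2}+s_{m+6})\,t^{11}+(1+s_{m+4})\,t^{15}+(1+s_{m+2})\,t^{16}\\
7&\text{odd}&(1+s_{m+7})(t^6+t^{11})+(1+s_{m+3}+s_{m+5})\,t^{14}\\
\bottomrule
\end{array}
\end{equation*}
\end{table}

\appendix
\section{Numerical values}
Table~\ref{values} lists some of the dimensions given by Corollary~\ref{small}.

\begin{table}[H]
\caption{$h^q(n,m)$ for even $m\le20$.}
\label{values}
\begin{equation*}
\begin{array}{ccccccccccc}
\toprule
(n,q)\,\backslash\, m&2&4&6&8&10&12&14&16&18&20\\
\midrule
(4,3)&1&1&1&2&1&2&2&2&2&3\\
(4,5)&0&0&0&0&1&0&1&1&1&1\\
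(5,7)&1&1&1&2&2&2&3&3&3&4\\
(6,5)&1&1&2&1&2&2&2&2&3&2\\
(6,8)&0&0&1&0&1&1&1&1&2&1\\
(7,11)&1&1&2&1&3&2&3&3&4&3\\
\bottomrule
\end{array}
\end{equation*}
\end{table}

\begin{thebibliography}{99}
\bibitem{BS} U.~Bader and R.~Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.
\bibitem{BD} J.~Bajpai and T.~Deng, \emph{Euler characteristics of $\SL_4(\Z)$ and $\GL_4(\Z)$, and their cohomological consequences}, arXiv:2608.29796.
\bibitem{BHHM} J.~Bajpai, G.~Harder, I.~Horozov and M.~Moya Giusti, \emph{Boundary and Eisenstein cohomology of $\SL_3(\Z)$}, Math. Ann. 377 (2020).
\bibitem{BCG} N.~Bergeron, P.~Charollois and L.~Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020).
\bibitem{Bo} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.
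\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.
\bibitem{Cl} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{EGS} Ph.~Elbaz-Vincent, H.~Gangl and C.~Soul\'e, \emph{Perfect forms, $K$-theory and the cohomology of modular groups}, Adv. Math. 245 (2013).
\bibitem{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Fr2} J.~Franke, \emph{A topological model for some summand of the Eisenstein cohomology of congruence subgroups}, in: Eisenstein series and applications, Progr. Math. 258, Birkh\"auser, 2008.
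\bibitem{FS} J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
\bibitem{Gon} A.~B.~Goncharov, \emph{The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. 110 (2001).
\bibitem{Ho1} I.~Horozov, \emph{Euler characteristics of arithmetic groups}, Math. Res. Lett. 12 (2005).
\bibitem{Ho2} I.~Horozov, \emph{Cohomology of $\GL_4(\Z)$ with non-trivial coefficients}, Math. Res. Lett. 21 (2014).
\bibitem{Ho3} I.~Horozov, \emph{Computations of cohomology of arithmetic groups, Part 1}, arXiv:2609.28869.
\bibitem{LSz} R.~Lee and R.~H.~Szczarba, \emph{On the torsion in $K_4(\Z)$ and $K_5(\Z)$}, Duke Math. J. 45 (1978).
\bibitem{LSch} J.-S.~Li and J.~Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).
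\bibitem{LSun} J.-S.~Li and B.~Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).
\bibitem{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem{So} C.~Soul\'e, \emph{The cohomology of $\SL_3(\Z)$}, Topology 17 (1978).
\bibitem{Sp} B.~Speh, \emph{Unitary representations of $\GL(n,\R)$ with non-trivial $(\mathfrak g,K)$-cohomology}, Invent. Math. 71 (1983).
\bibitem{VZ} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\bibitem{Wa} J.-L.~Waldspurger, \emph{Cohomologie des espaces de formes automorphes (d'apr\`es J.~Franke)}, S\'eminaire Bourbaki, Exp.~809, Ast\'erisque 241 (1997).
\end{thebibliography}
\end{document}
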